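\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\h}{\hbar}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\Gd}{\check G}
\newcommand{\Td}{\check T}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Log}{\operatorname{Log}}

\title{Exponential Sums, Quantum Toda Lattices, \\
Flag Manifolds and the $p$-adic Gamma Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf 0. Introduction.} The integral
\[ \int e^{(a+Q/a)/\h}\,\frac{da}{a} \]
solves the quantum Toda equation for two particles, which is also the quantum
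differential equation of $\CC P^1$. Over a finite field the same formula gives
the Kloosterman sum $\sum_a\psi(a+Q/a)$, and Dwork \cite{Dw} showed that this
sum is the trace of a $p$-adic analytic matrix attached to the differential
equation. Givental \cite{G} extended the first fact to manifolds of complete
flags. Chow \cite{C1} extended it to all flag manifolds $X=G/P$, using the
mirrors $(Y,\cF_Q)$ of Rietsch \cite{R}.

Here we extend the second fact. For every $X=G/P$ and every prime $p$ we prove
that the mirror isomorphism survives $p$-adic completion and respects Frobenius.
On the side of $X$, Frobenius is the series $\Phi(Q)$ determined by the quantum
differential equations and the $p$-adic Gamma class of $X$. We show that it
converges beyond the unit polydisc, and that
\[ \sum_{y\in Y(\FF_p)}\psi(\cF_Q(y))=(-p)^{\dim X}\,\tr\Phi(Q)^{-1}
\qquad\text{whenever all } Q_i^{p-1}=1 . \]
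Theorems 1, 4 and 5 give these results in equivariant form, for all finite
fields and all multiplicative twists of the sum. They settle the conjecture of
Bai, Pomerleano and Seidel \cite{BPS} for flag manifolds. Earlier work is
reviewed in the last section.

\bigskip

{\bf 1. The quantum $\mathcal D$-module.}
Let $G$ be a simple simply connected complex group, and let $T\subset B\subset P$
be a maximal torus, a Borel subgroup and a proper parabolic subgroup. Put
$X=G/P$ and $N=\dim X$. The $T$-fixed points of $X$ are the cosets $w\in W/W_P$,
and $e$ is the trivial coset. Let $\Lambda$ be the coweight lattice. We write
the equivariant parameter as $-\h x$ with $x\in\Lambda\otimes\CC$. The tangent
weights at $w$ are then $\h\beta(x)$, $\beta\in R_w$, where $R_e$ is the set of
positive roots outside the Levi subgroup of $P$ and $R_w=wR_e$.

The fundamental weights $\varpi_1,\dots,\varpi_k$ which extend to $P$ define
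divisor classes $D_1,\dots,D_k$. We normalize their equivariant lifts by
\[ D_i|_w=\h\,\delta_i(w,x),\qquad \delta_i(w,x)=\langle w\varpi_i-\varpi_i,x\rangle . \]
The forms $\delta_i(w,x)$ are integral on $\Lambda$ and vanish for $w=e$.

All degrees are complex degrees. We write $\|\cdot\|$ for the sum of the usual
absolute values of the coordinates, and $(z)_n=\Gamma(z+n)/\Gamma(z)$ for
$n\in\ZZ$. The letter $C$ denotes various constants.

The module $H=H^*_T(X,\QQ)[\h^{\pm1}]$ is free over $\QQ[\h^{\pm1}][x]$, with the
Schubert basis $\sigma_v$. Let $H_x$ be its fibre at $x$. The quantum
multiplication $\circ_Q$ defines commuting operators
\[ \nabla_i=\theta_i+\h^{-1}D_i\circ_Q ,\qquad \theta_i=Q_i\,\partial/\partial Q_i , \]
on $H[Q^{\pm1}]$. For $P=B$ this is the quantum Toda lattice with spectral
parameter $x$, see \cite{G,Ki}. The fundamental solution is the unique series
$M(Q,x)=1+\sum_{d>0}M_d(x)Q^d$ such that
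$M\nabla_i=(\theta_i+\h^{-1}D_i)M$. We put
\[ m_w(\alpha)=(M\alpha)|_w . \]
For $w\ne w'$ the linear form
$\ell_{ww'}(x)=\sum_i(\delta_i(w,x)-\delta_i(w',x))$ is non-zero. Let
\[ B_n(x)=\prod_{w\neq w'}\binom{\ell_{ww'}(x)+n}{n} . \]

{\bf Lemma 1.} {\em The matrix $B_{\|d\|}M_d$ is polynomial in $x$, of degree at
most $C\|d\|$. In particular $M$ is regular at $x=0$. Moreover $\det M=1$.}

{\em Proof.} Put $D=\sum D_i$ and $\theta=\sum\theta_i$. Then
\[ \theta M+\h^{-1}[D,M]=\h^{-1}M\,(D\circ_Q-D). \]
This determines $M_d$ recursively by inverting the operator
$\|d\|+\h^{-1}[D,\cdot\,]$, whose eigenvalues are $\|d\|$ and
$\|d\|+\ell_{ww'}(x)$. Cramer's rule gives the first claim. The diagonal entries
of $D\circ_Q$ have degree $1$, while $\deg Q_i\ge2$. Hence
$\theta\log\det M=\h^{-1}\tr(D\circ_Q-D)=0$. $\square$

\medskip

We will need the shift operators \cite[Theorem 3.14]{I}. For each
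$\mu\in\Lambda$ there is a $\QQ[\h^{\pm1},Q^{\pm1}]$-linear operator $S_\mu$ on
$H[Q^{\pm1}]$ such that, for all $w$,
\begin{equation}\label{shift}
m_w(S_\mu\alpha)(x)=Q^{\delta(w,\mu)}\prod_{\beta\in R_w}
\frac{\h^{-\beta(\mu)}}{(1+\beta(x))_{\beta(\mu)}}\;\;m_w(\alpha)(x+\mu).
\end{equation}
We have rescaled it by a monomial in $Q$. Its matrix is polynomial in $x$, and
it maps $H_{x+\mu}$ to $H_x$.

Now fix a prime $p$. Let $K=\QQ_p(\pi)$ with $\pi^{p-1}=-p$, let $|\cdot|$ be the
$p$-adic absolute value, and put $\h=1/\pi$ and $\Lambda_p=\Lambda\otimes\ZZ_p$.
The function
\[ g(n)=\frac{(pn)!}{(-p)^n\,n!} \]
extends continuously to $\ZZ_p$. In terms of Morita's Gamma function,
$g(z)=(-1)^{(p-1)z}\Gamma_p(pz)$, and $g(z)g(-z)=\pm1$.

Call a point $x\in\Lambda\otimes\ZZ_{(p)}$ {\em non-resonant} if no root and no
form $\ell_{ww'}$ takes an integer value at $x$. Such points are dense in
$\Lambda_p$. They are preserved by $x\mapsto px$ and by translations from
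$\Lambda$. For non-resonant $x$ define $\Phi_0(x):H_x\to H_{px}$ and $\Phi(Q,x)$ by
\begin{equation}\label{frob}
\begin{gathered}
(\Phi_0(x)\alpha)|_w=p^N\prod_{\beta\in R_w}g(\beta(x))\cdot\alpha|_w ,\\
\Phi(Q,x)=M(Q,px)^{-1}\,\Phi_0(x)\,M(Q^p,x).
\end{gathered}
\end{equation}
Since $\Gamma_p$ is analytic near $0$, the coefficients of this series have
limits as $x\to0$. The limit $\Phi(Q)$ is the unique power series solution of
\[ \theta_i\Phi+\pi(D_i\circ_Q)\Phi=p\pi\,\Phi\,(D_i\circ_{Q^p}),\qquad
\Phi(0)\alpha=p^{N-\deg\alpha}\,\widehat\Gamma_p\cup\alpha . \]
Here $\widehat\Gamma_p=\prod_j\Gamma_p(\pi t_j)$ is the {\em $p$-adic Gamma
class}, the $t_j$ being the Chern roots of $TX$.

\medskip

{\bf Theorem 1.} {\em The coefficients of $\Phi(Q,x)$ extend continuously to all
$x\in\Lambda_p$. For some $R>1$ the series converges on the polydisc
$|Q_i|\le R$, uniformly in $x$.}

\medskip

The proof is given in Section 3, together with that of Theorem 4.

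\bigskip

{\bf 2. The stationary phase integrals.}
In this section $\h$ is again a variable. Let $\Gd$ be the simply connected
Chevalley group over $\ZZ$ whose root system is dual to that of $G$. Thus
$\Lambda$ is the character lattice of its maximal torus $\Td$. Let $U,U_-$ be the
opposite maximal unipotent subgroups, $B_-=\Td U_-$, and let $u_i(a)\in U$ be the
simple root subgroups. Define $\chi_i:U\to\GG_a$ by
$\chi_i(u_j(a))=\delta_{ij}a$. Put $\chi=\sum\chi_i$ and $\chi_Q=\sum Q_i\chi_i$,
where $Q_i=1$ for the simple roots of the Levi subgroup. Let $w_P=w_0^Pw_0$ be
the product of the longest elements of $W_P$ and $W$, and $\bar w_P$ its standard
lift to $\Gd$. The mirror of $X$ is
\[ Y=B_-\cap U\bar w_PU,\qquad \cF_Q(u\,\bar w_P\,u')=\chi_Q(u)+\chi(u'), \]
together with the projection $\gamma:Y\to\Td$. We often omit the subscript $Q$.

We recall its coordinates \cite{BK,R,LT,C2}. Sending $u$ to the point of
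$B_-\cap U\bar w_Pu$ identifies $U\cap B_-w_P^{-1}B_-$ with $Y$. So $Y$ is an
affine open subscheme of a Schubert cell $\mathbb A^N_\ZZ$. For a reduced word of
$w_P^{-1}$, the products $u_{i_1}(a_1)\cdots u_{i_N}(a_N)$ form an open torus in
$Y$. On this torus
\[ \cF=\sum_{j=1}^Na_j+\sum_{i=1}^kQ_iW_i(a),\qquad
\gamma^x=\prod_{j=1}^Na_j^{-\beta_j(x)} , \]
where $\{\beta_1,\dots,\beta_N\}=R_e$ and the $W_i$ are Laurent polynomials with
non-negative integer coefficients. The form $\omega=\bigwedge da_j/a_j$ extends
to a volume form on $Y_\QQ$. For $SL_{n+1}/B$ and a suitable word these are the
torus, the phase function and the volume form of \cite{G}.

The mirror theorem over $\CC$ reads as follows. We have dropped from the
integrand a power of $Q$, which accounts for our normalization of the $D_i$.

\medskip

{\bf Chow's Theorem} (\cite{C1}). {\em The cokernel of
\[ \h d+d\cF+\h\,d\log\gamma^x:\ \Omega^{N-1}(Y_\CC)[\h,\h x,Q^{\pm1}]\to
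\Omega^{N}(Y_\CC)[\h,\h x,Q^{\pm1}] \]
is isomorphic to $H^*_T(X,\CC)[\h,Q^{\pm1}]$ over $\CC[\h,\h x,Q^{\pm1}]$. If
$[\eta]$ denotes the image of $\eta\omega$, then $[1]=1$ and
$[\h\theta_i\eta+Q_iW_i\eta]=\h\nabla_i[\eta]$. The isomorphism is graded, with
$\deg a_j=\deg\h=\deg\h x=1$.}

\medskip

For $x\in\Lambda$ the function $\gamma^x$ is single-valued, so one may integrate
over the compact torus in the coordinates $a_j$. Up to the factor $(2\pi i)^N$
this stationary phase integral is the constant term $\CT$ of the integrand. The
next theorem shows that this one cycle produces the solutions attached to all
the fixed points, as $x$ moves through the Weyl chambers.

\medskip

{\bf Theorem 2.} {\em Let $\eta\in\mathcal O(Y)$, and let $x\in\Lambda$ satisfy
$\beta(x)\ge0$ for all $\beta\in R_w$. Then $m_w[\eta]$ is regular at $x$, and}
\[ \CT\big(\eta\,\gamma^xe^{\cF/\h}\big)=Q^{\delta(w,x)}
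\prod_{\beta\in R_w}\frac{\h^{-\beta(x)}}{\beta(x)!}\;\;m_w[\eta](x). \]

{\em Proof.} First let $x$ be a variable. Define a linear functional on Laurent
polynomials, and then a series in $Q$, by
\[ \langle a^{-n}\rangle_x=\prod_j\frac{\h^{-n_j}}{(1+\beta_j(x))_{n_j}},\qquad
I(\eta)=\big\langle\eta\,e^{\sum Q_iW_i/\h}\big\rangle_x . \]
The functional kills the images of the operators
$\h a_j\partial/\partial a_j+a_j-\h\beta_j(x)$. Hence $I(\eta)$ depends only on
$[\eta]$, and $\theta_iI=I\nabla_i$. Write $I=\sum f_wm_w$ with Laurent series
$f_w(Q)$. Then $\theta_if_w=\delta_i(w,x)f_w$, so $f_w=0$ for $w\ne e$ and $f_e$
is independent of $Q$. Taking $\eta=1$ we get $I=m_e$.

Now let $\mu\in\Lambda$. By Lemma 1 the series $m_w(S_\mu[\eta])$ is regular at
$x=0$. Its value there is the restriction of a non-equivariant class to a point,
so it does not depend on $w$. For $w=e$, formula (\ref{shift}) and the identity
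$m_e=I$ give $m_e(S_\mu[\eta])=I(\eta\gamma^\mu)$. At $x=0$ this equals
$\CT(\eta\gamma^\mu e^{\cF/\h})$, because
$\langle a^{-n}\rangle_0=\CT(a^{-n}e^{\sum a_j/\h})$. Finally, if
$\beta(\mu)\ge0$ on $R_w$, the product in (\ref{shift}) is regular and non-zero
at $x=0$. Evaluating (\ref{shift}) there proves the theorem at the point $\mu$.
$\square$

\medskip

The lattice points of a Weyl chamber are Zariski dense, so Theorem 2 determines
all the series $m_w[\eta]$, and hence $[\eta]$. Comparing with (\ref{shift}) we
obtain

\medskip

{\bf Corollary 1.} {\em Chow's isomorphism is defined over $\QQ$, and
$[\gamma^\mu\eta]=S_\mu[\eta]$ for all $\mu\in\Lambda$ and
$\eta\in\mathcal O(Y)$.}

\medskip

Fix homogeneous generators $y_1,\dots,y_s$ of the ring $\mathcal O(Y)$ over $\ZZ$.

\medskip

{\bf Corollary 2.} {\em Let $\eta$ be a product of at most $n$ generators,
$n\ge2$. Then $[\eta]=\sum c_{v,d}(x)Q^d\sigma_v$, where $\|d\|\le Cn$ and the
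$c_{v,d}$ are polynomials in $x$ of degree at most $Cn$.}

{\em Proof.} Since $\cF$ has non-negative coefficients, the monomials $Q^da^c$
occurring in $e^\cF$ form a semigroup $\Sigma$. Apply Theorem 2 to $\eta=1$ and a
regular antidominant $x$. It shows that $\Sigma$ contains a monomial with all
$c_j<0$. Since $\Sigma$ also contains the $a_j$, for every $c\in\ZZ^N$ it
contains some $Q^{d'}a^c$ with $\|d'\|\le C\|c\|$.

Let $w$ and $x$ be as in Theorem 2. If $Q^d$ occurs in
$\CT(a^c\gamma^xe^{\cF/\h})$, then $Q^{d+d'}$ occurs in
$\CT(\gamma^xe^{\cF/\h})$, and so $d+d'\ge\delta(w,x)$. The monomials $a^c$ of
$\eta$ satisfy $\|c\|\le Cn$. Therefore all exponents of the $Q_i$ in each
$m_w[\eta]$ are at least $-Cn$, and the same holds for $[\eta]$. But $[\eta]$ is
homogeneous of degree at most $Cn$ and polynomial in $\h$ and $\h x$, and
$\deg Q_i>0$. The upper bounds follow. $\square$

\bigskip

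{\bf 3. The Frobenius structure.} From now on $\h=1/\pi$. We begin with three
elementary estimates.

\medskip

{\bf Lemma 2.} {\em $(a)$ For $n\ge0$ we have $1\le|n!/\pi^n|\le p(n+1)$.

$(b)$ Let $e_i$ be a basis of $\Lambda$, let $x_0\in\Lambda_p$, and let $f$ be a
polynomial of degree at most $n$. Suppose that $|f|\le1$ at the points
$x_0+\sum n_ie_i$ with $0\le n_i\le n$. Then $|f|\le1$ on $\Lambda_p$, and the
Taylor coefficients of $f$ of order $j$ at any point of $\Lambda_p$ are bounded
by $n^j$.

$(c)$ If $z\in\ZZ_{(p)}\setminus\ZZ$ has denominator $b$, then
$\big|\binom{z+n}{n}\big|^{-1}\le b(\|z\|+n)$.}

{\em Proof.} Part $(a)$ follows from Legendre's formula. For $(b)$, use Newton
interpolation and the identity
$\binom{\varepsilon}{m}=\pm\frac{\varepsilon}{m}\prod_{0<i<m}(1-\varepsilon/i)$.
For $(c)$, note that $p^j$ divides at most $\lfloor n/p^j\rfloor+1$ of the numbers
$z+1,\dots,z+n$, and divides none of them if $p^j>b(\|z\|+n)$. $\square$

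\medskip

The main estimate says that the reduction of a form to the Schubert basis costs
only logarithmically many powers of $p$.

\medskip

{\bf Theorem 3.} {\em In Corollary 2 we have $|c_{v,d}(x)|\le n^C$ for all
$x\in\Lambda_p$. For non-resonant $x$ the series $M(Q,x)^{\pm1}$ converge on the
open polydisc $|Q_i|<1$.}

{\em Proof.} Fix $w$. Let $r_d(x)$ be the coefficient of $Q^d$ in $m_w[\eta]$,
and put $l=n+\|d\|$. By Lemma 1 and Corollary 2 there is $l'\le Cl$ such that
$B_{l'}r_d$ is a polynomial of degree at most $Cl$.

Choose a closed Weyl chamber on which all $\beta\in R_w$ are non-negative, and
let $x$ be one of its lattice points. Every coefficient of
$\CT(\eta\gamma^xe^{\pi\cF})$ is a sum of integer multiples of the numbers
$\pi^j/j!$. Theorem 2 and Lemma 2$(a)$ therefore give
$|r_d(x)|\le C(1+\|x\|)^N$. The polynomial $B_{l'}$ is integer-valued on
$\Lambda$, and the lattice points of the chamber are the non-negative
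combinations of a basis of $\Lambda$. By Lemma 2$(b)$, $|B_{l'}r_d|\le l^C$ on
all of $\Lambda_p$. Now fix a non-resonant point $x_0$. Lemma 2$(c)$ yields
\begin{equation}\label{est}
|r_d(x)|\le(n+\|d\|+\|x\|)^C\qquad\text{for } x\in x_0+\Lambda .
\end{equation}
This estimate holds for all $w$ at the same points $x$.

By the localization formula, the inverse of the matrix $(\sigma_v|_w)$ has
products of roots as denominators. On $x_0+\Lambda$ its entries are thus bounded
by $(2+\|x\|)^C$, and (\ref{est}) holds for the Schubert coordinates of $M[\eta]$
as well. Each $\sigma_v$ is a finite combination of classes $[\eta]$ with
coefficients in $K[x,Q^{\pm1}]$. Hence the entries of $M_d(x)$ are bounded by
$(2+\|d\|+\|x\|)^C$. Since $\det M=1$, so are those of the coefficients of
$M^{-1}$. This proves the second assertion.

Finally, write $[\eta]=M^{-1}\cdot M[\eta]$. By Corollary 2, only exponents of
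size at most $Cn$ in the two factors contribute to the non-zero coefficients
$c_{v,d}$. Hence $|c_{v,d}(x)|\le(n+\|x\|)^C$ on $x_0+\Lambda$. As
$\deg c_{v,d}\le Cn$, one more use of Lemma 2$(b)$ finishes the proof. $\square$

\medskip

Let $A^\dagger$ be the algebra of overconvergent functions on $Y\times\GG_m^k$
over $K$, see \cite{MW}. Its elements are the sums $\sum b_{m,d}\,y^mQ^d$ whose
coefficients decrease exponentially in $\|m\|+\|d\|$. Let $x\in\Lambda_p$. By
Corollary 2 and Theorem 3 the series $\sum b_{m,d}\,Q^d[y^m]$ converges on some
polyannulus $R^{-1}\le|Q_i|\le R$ with $R>1$, uniformly in $x$. By continuity it
vanishes on the relations between the $y_i$ and on twisted exact forms. Thus
$\eta\mapsto[\eta]$ extends to $A^\dagger$, and it still commutes with the
$\nabla_i$.

Choose a lift $F$ of Frobenius to the weak completion of $Y$ over $\ZZ_p$. Extend
it $K$-linearly to $A^\dagger$ by $F^*Q_i=Q_i^p$. Dwork's Frobenius operator is
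the pull-back of the integrand:
\[ \varphi_x(\eta)=\frac{F^*(\eta\,\gamma^xe^{\pi\cF}\omega)}{\gamma^{px}e^{\pi\cF}\omega}
=F^*\eta\cdot\frac{F^*\gamma^x}{\gamma^{px}}\cdot e^{\pi(F^*\cF-\cF)}\cdot
\frac{F^*\omega}{\omega}\ . \]
The second factor has the form $\prod(1+ph_i)^{x_i}$, and the third has the form
$e^{\pi(\cF^p-\cF)}e^{\pi ph}$, with integral $h_i,h\in A^\dagger$. Dwork's series
$e^{\pi(z^p-z)}$ is overconvergent. So $\varphi_x$ acts on $A^\dagger$,
continuously and with uniform bounds in $x\in\Lambda_p$. The same pull-back
defines a morphism of the twisted de Rham complexes with parameters $(Q^p,x)$
and $(Q,px)$, and it satisfies $\nabla_i\varphi_x=p\,\varphi_x\nabla_i$.

\medskip

{\bf Theorem 4.} {\em For all $\eta\in A^\dagger$ and $x\in\Lambda_p$,}
\[ [\varphi_x(\eta)](Q,px)=\Phi(Q,x)\ [\eta](Q^p,x). \]

{\em Proof of Theorems 1 and 4.} Apply $\varphi_x$ to algebraic representatives
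of the $\sigma_v$. We obtain a matrix $\Psi(Q,x)$ of Laurent series which
converge on a polyannulus $R^{-1}\le|Q_i|\le R$, uniformly in $x$, and have
coefficients continuous in $x$. The identity of Theorem 4 holds with $\Psi$ in
place of $\Phi$: for algebraic $\eta$ because $\varphi_x$ preserves exact forms,
and in general by continuity. It remains to show that $\Psi=\Phi$ at
non-resonant points.

At such a point, by Theorem 3, the product
\[ \Theta=M(Q,px)\,\Psi(Q,x)\,M(Q^p,x)^{-1} \]
is a Laurent series convergent for $R^{-1}\le|Q_i|<1$. Written in the fixed point
coordinates, its entries satisfy
\[ \big(\theta_i+p\delta_i(w,x)-p\delta_i(w',x)\big)\Theta_{ww'}=0 . \]
Since $p\ell_{ww'}(x)\notin\ZZ$, the matrix $\Theta$ is diagonal and independent
of $Q$. So $\Psi$ contains no negative powers of the $Q_i$, and by continuity
this is true for all $x\in\Lambda_p$. The diagonal entries of $\Theta$ are the
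values of the functions $\tau_w(x)=(\Psi(0,x)\,1)|_w$, which are continuous on
$\Lambda_p$.

We compute $\tau_w$ at the points $x\in\Lambda$ with $\beta(x)\ge0$ on $R_w$. For
$\rho<1$ let $|\cdot|_\rho$ be the Gauss norm on Laurent series with $|a_j|=\rho$
and $|Q_i|=\rho^c$. Take $c$ so large that $|\cF|_\rho<1$. On the torus we have
$F^*a_j=a_j^p(1+pf_j)$, and $|pf_j|_\rho<1$ for $\rho$ close to $1$. Hence $F^*$
is continuous from $|\cdot|_{\rho^p}$ to $|\cdot|_\rho$. It takes the exact forms
$a^n\omega$, $n\neq0$, to exact forms, and it takes $\omega$ to $p^N\omega$ plus
an exact form. The series $e^{\pi\cF}$ converges in both norms. Consequently
\[ \CT\big(\varphi_x(1)\,\gamma^{px}e^{\pi\cF}\big)(Q)
=p^N\,\CT\big(\gamma^xe^{\pi\cF}\big)(Q^p). \]
For $\rho$ close to $1$, Theorem 2 applies to the left side by continuity. Apply
it to both sides and compare the coefficients of $Q^{p\delta(w,x)}$. We get
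\[ \tau_w(x)=p^N\prod_{\beta\in R_w}
\frac{\pi^{\beta(x)}\,(p\beta(x))!}{\pi^{p\beta(x)}\,\beta(x)!}
=p^N\prod_{\beta\in R_w}g(\beta(x)). \]
The lattice points of each Weyl chamber are dense in $\Lambda_p$. So this formula
holds for all $x\in\Lambda_p$ and all $w$, and $\Theta=\Phi_0(x)$. $\square$

\medskip

{\em Remark.} For $P=B$ we have obtained an overconvergent Frobenius
transformation of the quantum Toda lattice of any type, from any spectral
parameter $x\in\Lambda_p$ to $px$.

\bigskip

{\bf 4. Exponential sums.} Let $q=p^f$, and let $K_q$ be the unramified extension
of $K$ with residue field $\FF_q$. We identify elements of $\FF_q$ with their
Teichm\"uller lifts. Let $\psi$ be the additive character of $\FF_q$ given by the
series $e^{\pi(z-z^q)}$. Fix $Q\in(\FF_q^*)^k$ and $x\in\frac1{q-1}\Lambda$, and
put $\xi_x(t)=t^{-(q-1)x}$. Every character of $\Td(\FF_q)$ is of this form.

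Let $\cL$ be the overconvergent $F$-isocrystal of rank one on $Y_{\FF_q}$ with
the connection $d+\pi\,d\cF+d\log\gamma^x$. It is the product of the pull-backs
of the Dwork and Kummer isocrystals, and its Frobenius is the multiplication by
$(F^*)^f(\gamma^xe^{\pi\cF})/\gamma^xe^{\pi\cF}$. On the quantum side define
\[ \Phi_q=S_{(q-1)x}\ \Phi(Q,p^{f-1}x)\,\Phi(Q^p,p^{f-2}x)\cdots\Phi(Q^{p^{f-1}},x) . \]
By Theorem 1 this is a well-defined endomorphism of $H_x\otimes K_q$.

\medskip

{\bf Theorem 5.} {\em The rigid cohomology $H^i(Y_{\FF_q},\cL)$ vanishes for
$i\ne N$. The map $\eta\omega\mapsto[\eta]$ is an isomorphism
$H^N(Y_{\FF_q},\cL)\to H_x\otimes K_q$ which transforms Frobenius into $\Phi_q$.
Consequently}
\[ \sum_{y\in Y(\FF_q)}\psi(\cF_Q(y))\,\xi_x(\gamma(y))=(-q)^N\tr\Phi_q^{-1}. \]

We need two lemmas. In them we use the six operations on holonomic arithmetic
$\mathcal D$-modules over $\FF_q$, see \cite{AC} and \cite[\S2]{XZ}, with the
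notation customary for $\ell$-adic sheaves. The properties used are duality,
proper and smooth base change, and the following. There is a perverse
$t$-structure. Perverse objects have finite length, and the simple ones are
intermediate extensions of irreducible isocrystals. Direct images $f_*$ under
affine maps preserve $D^{\le0}$. The direct image to a point of an
overconvergent $F$-isocrystal on a smooth variety is its rigid cohomology.

\medskip

{\bf Lemma 3.} {\em The complex $\cK=\gamma_*\cL[N]$ on $\Td$ is perverse.}

{\em Proof} (cf.\ \cite{BBM,BD}). Since $\gamma$ is affine, $\cK\in D^{\le0}$. By
duality, the opposite bound amounts to
\begin{equation}\label{van}
H^i_c(Y,\cL^{-1}\otimes\gamma^*\cA)=0\quad\text{for } i>N
\text{ and all perverse } \cA \text{ on } \Td .
\end{equation}
We may absorb the Kummer factor into $\cA$. Then $\cL=E(\cF)$, where $E(\phi)$
denotes the pull-back of Dwork's isocrystal by a function $\phi$.

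Put $\nu=\dim U$. Let $\cB$ be the extension by zero to $\Gd$ of the complex
$\cA(t)\otimes E(\chi(u'))[2\nu]$ on the open cell $\{u_-tu'\}=U_-\Td U$. It lies
in $D^{\le0}$ and is pulled back from $U_-\backslash\Gd$. Put
$\cC=E(\chi_Q)\boxtimes\cB\,[\nu]$ on $U\times\Gd$, and let
$\kappa:U\times\Gd\to\Gd$ be the multiplication. We claim that
$\kappa_!\cC=\kappa_*\cC$.

The map $\kappa$ is the open embedding $j(u,h)=(uB_-,uh)$ into
$\Gd/B_-\times\Gd$, followed by a proper projection. So it suffices to prove
$j_!\cC=j_*\cC$. This can be checked after pull-back along the smooth surjection
$(h',h)\mapsto(h'B_-,h'h)$ from $\Gd\times\Gd$. Over $h'=utu_-$ the pull-back of
$\cC$ is $E(\chi_Q(u))\otimes\cB(th)[\nu]$. It comes from a complex $\cC'$ on the
open subset $UB_-/U_-\times\Gd$ of $\Gd/U_-\times\Gd$. The action of $U$ on the
first factor multiplies $\cC'$ by $E(\chi_Q)$. By smooth base change the same
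holds for the $*$-extension of $\cC'$. A point outside the open subset is fixed
by a $U$-conjugate of a simple root subgroup, on which $\chi_Q$ is a non-zero
linear function. If $V$ is the stalk at this point, the constant complex $V$ on
that line is isomorphic to $V\otimes E(\chi_Q)$. Taking cohomology we get $V=0$.
The claim follows.

As $\kappa$ is affine, $\kappa_!\cC\in D^{\le0}$. The orbit $U\bar w_PU$ has
dimension $\nu+N$. Hence the stalk of $\kappa_!\cC$ at a general closed point of
this orbit lies in degrees $\le-\nu-N$. On the other hand, the fibre of the
multiplication $U\times B_-\times U\to\Gd$ over any point of the orbit is
$Y\times\mathbb A^{\nu-N}$, and $\chi_Q(u)+\chi(u')$ restricts to it as
$\mathrm{const}-\cF$. So the stalk is
$R\Gamma_c(Y,E(-\cF)\otimes\gamma^*\cA)[\nu+2N]$. This proves (\ref{van}).
$\square$

\medskip

Choose coordinates $t_1,\dots,t_r$ on $\Td=\GG_m^r$. For $n=(n_1,\dots,n_r)$ let
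$K_{q,n}=K_q[\varepsilon_1,\dots,\varepsilon_r]/(\varepsilon_i^{n_i})$. Let
$\Log_n$ be the unipotent isocrystal $K_{q,n}\otimes\mathcal O$ with the
connection $d+\sum\varepsilon_i\,d\log t_i$.

\medskip

{\bf Lemma 4.} {\em For every perverse $\cK$ on $\GG_m^r$ there is $n$ such that
the maps $H^i(\cK\otimes\Log_n)\to H^i(\cK)$ vanish for all $i<0$.}

{\em Proof} (cf.\ \cite{GL}). The case $r=0$ is trivial, and we use induction.
Let $\mathrm{pr}$ be the projection forgetting $t_1$. Put
$\cK_m=\mathrm{pr}_*(\cK\otimes\Log_{(m,1,\dots,1)})$. This complex lies in
perverse degrees $-1$ and $0$. Let $\cN_m$ and $\cK_m^0$ be its cohomology
objects in these degrees. Multiplication by $\varepsilon_1$ gives exact sequences
\[ 0\to\cN_{m-1}\to\cN_m\to\cN_1 . \]
The lengths of the $\cN_m$ are bounded. By left exactness it is enough to check
this for simple $\cK$. If $\cN_1=0$, then all $\cN_m=0$. Otherwise, by
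adjunction, $\cK=\mathrm{pr}^*\cK'[1]$ with $\cK'$ simple, and then $\cN_m=\cK'$
for all $m$.

So for large $m$ the map $\cN_m\to\cN_1$ is zero, and $\cK_m\to\cK_1$ factors
through $\cK_m^0$. It remains to apply the induction hypothesis to $\cK_m^0$.
$\square$

\medskip

{\em Proof of Theorem 5.} Let $\Omega_n$ be the overconvergent de Rham complex of
$\cL\otimes\gamma^*\Log_n$. It is obtained from the complex $\Omega$ of $\cL$ by
replacing $x$ with $x+\varepsilon$. By Theorem 3 and Lemma 2$(b)$ the map
$\eta\mapsto[\eta]$ converges over $K_{q,n}$ as well. It maps $H^N(\Omega_n)$
onto a free $K_{q,n}$-module of rank $b=\rk H^*(X)$.

The space $H^N(\Omega)$ is finite-dimensional \cite{K1}. By the open mapping
theorem the exact forms are therefore closed in $\Omega^N$. Algebraic forms are
dense, so they span $H^N(\Omega)$, and $\dim H^N(\Omega)\le b$ by Chow's Theorem.
Hence $H^N(\Omega)\to H_x\otimes K_q$ is an isomorphism. By Nakayama's lemma
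$H^N(\Omega_n)$ has $b$ generators, and so it is free over $K_{q,n}$.

Suppose that $H^i(\Omega)\ne0$ for some $i<N$, and take the largest such $i$. The
complex $\Omega_n$ is an iterated extension of copies of $\Omega$, so
$H^j(\Omega_n)=0$ for $i<j<N$. It consists of free $K_{q,n}$-modules, its top
cohomology is free, and its reduction modulo $\varepsilon$ is $\Omega$. By the
universal coefficient spectral sequence, $H^i(\Omega_n)\to H^i(\Omega)$ is
surjective for every $n$. But $H^i(\Omega_n)=H^{i-N}(\Td,\cK\otimes\Log_n)$, and
by Lemmas 3 and 4 this map is zero for some $n$. This contradiction proves the
vanishing.

Frobenius acts on $\Omega^N$ as
$\gamma^{(q-1)x}\varphi_{p^{f-1}x}\cdots\varphi_{px}\varphi_x$. Theorem 4 and
Corollary 1 identify it with $\Phi_q$. The last assertion is the trace formula
for rigid cohomology \cite{EL}. $\square$

\medskip

{\bf Corollary 3.} {\em All eigenvalues of $\Phi_q$ are algebraic numbers whose
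complex absolute values equal $q^{N/2}$. In particular, for every character $\xi$
of $\Td(\FF_q)$ and every $Q\in(\FF_q^*)^k$,}
\[ \Big|\sum_{y\in Y(\FF_q)}\psi(\cF_Q(y))\,\xi(\gamma(y))\Big|_\CC
\le\rk H^*(X)\cdot q^{N/2}. \]

{\em Proof.} The eigenvalues are algebraic by Theorem 5, applied to all
extensions of $\FF_q$. By the $p$-adic Weil II theorem \cite{K2} their complex
absolute values are at least $q^{N/2}$. So it suffices to show that
$\det\Phi_q$ is $q^{Nb/2}$ times a root of unity.

The pairs $(w,\beta)$ with $\beta\in R_w$ carry the involution
$(w,\beta)\mapsto(s_\beta w,-\beta)$. The polynomial
$\Delta(x)=\det(\sigma_v|_w)$ is homogeneous of degree
$\sum\deg\sigma_v=Nb/2$. Since $\det M=1$ and $g(z)g(-z)=\pm1$, formula
(\ref{frob}) gives
\[ \det\Phi(Q,x)=\pm p^{Nb}\Delta(x)/\Delta(px)=\pm p^{Nb/2}. \]
In (\ref{shift}) each orbit of the involution contributes the factor
$\pm\beta(x)/\beta(x+\mu)$ to $\det S_\mu$. The remaining factors are a monomial
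$Q^d$ and $\Delta(x+\mu)/\Delta(x)$. So $\det S_\mu$ tends to $\pm Q^d$ as
$x\to\infty$ in a general direction. Being polynomial in $x$, it equals
$\pm Q^d$, which is a root of unity at our point $Q$. $\square$

\bigskip

{\bf 5. The mirror conjecture.} In the form proved in \cite{G}, the conjecture
says that the quantum differential equations of a manifold are solved by
stationary phase integrals on its mirror. For flag manifolds it was carried
further by Rietsch \cite{R,R2} and by Lam and Templier \cite{LT}, among others,
and completed by Chow \cite{C1}. It has since been extended to big quantum
cohomology \cite{HL}, and the totally positive cycle has been matched with the
complex Gamma class \cite{C2}. These theorems concern the mirror over $\CC$, and
we have used \cite{C1} as an input.

The mirror is defined over $\ZZ$, and so one may ask whether quantum cohomology
also determines its exponential sums. Bai, Pomerleano and Seidel \cite{BPS}
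conjectured that, for every monotone symplectic manifold, the Frobenius structure
whose constant term is the $p$-adic Gamma class is overconvergent. Up to
normalization, their series is the restriction of $\Phi(Q,0)$ to the
anticanonical direction. Thus Theorem 1 proves their conjecture for all $G/P$.
Theorems 4 and 5 identify this series with the Frobenius of the mirror.

The earlier cases known to me are the following.

\medskip

$1$) Projective spaces correspond to the work of Dwork \cite{Dw} and Sperber
\cite{S} on Kloosterman sums.

\medskip

$2$) Xu and Zhu \cite{XZ} constructed Frobenius structures on the Frenkel--Gross
connections. Their traces are the Kloosterman sums of Heinloth, Ng\^o and Yun
\cite{HNY}. By \cite{LT} this gives a Frobenius structure and a trace formula for
minuscule flag manifolds at $x=0$, without a description of the constant term by
the Gamma class.

\medskip

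$3$) The conjecture itself is proved in \cite{BPS} for toric Fano manifolds and
for Grassmannians.

\medskip

Several ideas above are borrowed. The $p$-adic continuity of Frobenius in the
exponents is the Boyarsky principle of Dwork \cite{Dw2}, which Kedlaya \cite{K3}
used to compute Frobenius structures of hypergeometric equations. For $\mu$ in
the coroot lattice, the formula in Corollary 1 is part of \cite{C1}. The
cleanness argument in Lemma 3 is that of Bezrukavnikov, Braverman and Mirkovi\'c
\cite{BBM}, and the corresponding exactness for $\ell$-adic sheaves appears in
\cite{BD}. Lemma 4 is a version of the exactness of the Mellin transform of
Gabber and Loeser \cite{GL}.

The new step is Theorem 3. Estimates of this kind are usually derived from the
non-degeneracy of the phase function at infinity modulo $p$. Here they come from
the integrality of one stationary phase integral and from the density of every
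Weyl chamber in $\Lambda_p$. This is why no prime has to be excluded. The method
does not determine the best radius $R$ in Theorem 1, nor the $p$-adic valuations
of the eigenvalues of $\Phi_q$.

\end{document}
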